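\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Subcritical and Critical Gaussian Multiplicative Chaos\\ for the Classical Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p_N$ be the characteristic polynomial of a Haar distributed unitary, orthogonal or symplectic matrix of size $N$. For all $\alpha>-1/2$ and $\beta\in i\mathbb{R}$ we study the measure on the whole unit circle whose density is $|p_N|^{2\alpha}e^{2i\beta\Im\log p_N}$ divided by its expectation. If $\alpha^2-\beta^2<1$, it converges to subcritical Gaussian multiplicative chaos. If $\alpha^2-\beta^2=1$, it converges to critical Gaussian multiplicative chaos after multiplication by $\sqrt{\log N}$. If $\alpha^2-\beta^2>1$, it tends to zero even after this multiplication. For the orthogonal and symplectic groups, convergence was known in part of the $L^2$-phase by work of Forkel and Keating. The main step of the proof replaces almost all Fourier modes of $\log p_N$ by Gaussians that are independent of the matrix.
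\end{abstract}

\section{Introduction}

The logarithm of the characteristic polynomial of a large Haar distributed matrix is close to a log-correlated Gaussian field. One therefore expects powers of the characteristic polynomial, divided by their means, to converge to the Gaussian multiplicative chaos (GMC) measures of that field. For the unitary group the field was identified by Hughes, Keating and O'Connell \cite{HKO}, and Webb \cite{Webb} proved convergence to GMC in the $L^2$-phase. Nikula, Saksman and Webb \cite{NSW} reached all subcritical positive powers of the modulus. Lambert and Najnudel \cite{LN} covered the subcritical phase for the modulus, and separately for the argument, in all circular $\beta$-ensembles. For counting functions of Hermitian ensembles see \cite{CFLW}, and \cite{DL} for the Jacobi unitary ensemble.

The orthogonal and symplectic groups were treated by Forkel and Keating \cite{FK}; see also Chapter 3 of Forkel's thesis \cite{For}. In the notation of Definition \ref{def:mu} below, they proved convergence on the whole circle for $\alpha^2-\beta^2<1/2$ and $0\le\alpha<1/2$. With neighbourhoods of $\pm1$ removed, they proved it for $\alpha^2-\beta^2<1/2$ and $\alpha>-1/4$. They expected the result to extend to the subcritical phase $\alpha^2-\beta^2<1$.

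Less is known at the critical point. For circular $\beta$-ensembles, critical chaos has been obtained from the associated orthogonal polynomials, as a spectral measure \cite{CN} and as the limit of a derivative martingale \cite{PZ,LNPZ}. For the characteristic polynomial itself, Cai, Fang and Guo \cite{CFG} recently announced a critical limit for complex i.i.d.\ matrices.

In this paper we prove the extension expected in \cite{FK,For}, on the whole circle and for every $\alpha>-1/2$, and we also prove convergence at the critical point. To our knowledge the critical statement is new for each of the classical compact groups, including $U(N)$. No Riemann-Hilbert analysis is used.

\section{Statement of Results and Strategy of Proof}

Let $G(N)$ be one of $U(N)$, $O(N)$, $SO(N)$, $SO^-(N)$, $Sp(N)$. Here $N$ is always the size of the matrix, so it is even in the last case, and $SO^-(N)$ is the coset of determinant $-1$. We set $\varsigma=0$ in the unitary case, $\varsigma=1$ in the three orthogonal cases and $\varsigma=-1$ in the symplectic case. We write $\TT=\mathbb{R}/2\pi\mathbb{Z}$, and call $(0,\pi)$ and $(-\pi,0)$ the two half circles.

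\begin{definition}\label{def:mu}
Let $\alpha>-1/2$, $\beta\in i\mathbb{R}$ and $w=\alpha+\beta$, so that $|w|^2=\alpha^2-\beta^2$. Let $e^{i\theta_1},\dots,e^{i\theta_N}$ be the eigenvalues of a Haar distributed $U\in G(N)$. With principal branches, put $\log p_N(x)=\sum_{j=1}^N\log(1-e^{i(\theta_j-x)})$ and
\[
f_N(x)=|p_N(x)|^{2\alpha}e^{2i\beta\Im\log p_N(x)}=e^{\Re(2w\log p_N(x))},\qquad
\mu_{N,w}(\mathrm{d}x)=\frac{f_N(x)}{\E f_N(x)}\dd x .
\]
\end{definition}

To describe the limit, let $\cN_1,\cN_2,\dots$ be independent standard Gaussians, complex if $\varsigma=0$ and real otherwise. The fields $X_k(x)=-2\sum_{j\le k}j^{-1/2}\Re(w\cN_je^{-ijx})$ have covariance
\begin{equation}\label{eq:Ck}
\cC_k(x,y)=\sum_{j\le k}\frac2j\Big(|w|^2\cos j(x-y)+\varsigma^2\Re\big(w^2e^{-ij(x+y)}\big)\Big).
\end{equation}
They converge to a generalized Gaussian field $X$ with covariance
\[
\cC(x,y)=-2|w|^2\log|e^{ix}-e^{iy}|-2\varsigma^2\Re\big(w^2\log(1-e^{-i(x+y)})\big).
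\]
For $\varsigma\ne0$ this has the law of the field $Y_{\alpha,\beta}$ of \cite{For}. We write $\cC_k(x)=\cC_k(x,x)$ and $\cE_k(x)=e^{X_k(x)-\cC_k(x)/2}$.

If $|w|<1$, the subcritical GMC measure $\mu_w$ is the almost sure limit of the martingale $\cE_k(x)\dd x$, and it is non-trivial \cite{Kah,Ber}. If $|w|=1$, then on each half circle $X/\sqrt2$ has covariance $-\log|x-y|$ plus a smooth function, so the following result applies (see \cite[Theorem 5.3]{JSW} and \cite{DRSV,Lac,Pow}). Let $X^{(k)}$ be the convolution of $X$ with a smooth compactly supported probability density, rescaled to width $1/k$. Then
\begin{equation}\label{eq:critical}
\sqrt{\log k}\;e^{X^{(k)}(x)-\frac12\E X^{(k)}(x)^2}\dd x
\end{equation}
converges vaguely in probability on each half circle to a non-trivial measure without atoms. This is the critical GMC measure $\mu_w$. We give it no mass at $0$ and $\pi$, and will see that it is almost surely finite.

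Our result is the following.

\begin{theorem}\label{thm:main}
Let $G(N)$ be any of the families above, $\alpha>-1/2$ and $\beta\in i\mathbb{R}$. As $N\to\infty$, the following limits hold in distribution, in the space of finite measures on $\TT$ with the topology of weak convergence:
\begin{enumerate}
\item[(i)] if $\alpha^2-\beta^2<1$, then $\mu_{N,w}\to\mu_w$;
\item[(ii)] if $\alpha^2-\beta^2=1$, then $\sqrt{\log N}\,\mu_{N,w}\to\mu_w$;
\item[(iii)] if $\alpha^2-\beta^2>1$, then $\sqrt{\log N}\,\mu_{N,w}\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\alpha\le-1/2$ the expectation $\E f_N(x)$ is infinite, so the theorem covers every $w$ for which $\mu_{N,w}$ is defined. In case (iii) one expects a purely atomic limit under a stronger normalization. We do not prove this.
\end{remark}

\noindent\textbf{Proof strategy:} Until Section \ref{sec:proof} we exclude $O(N)$, which is a mixture of $SO(N)$ and $SO^-(N)$. Put $M=N-\varsigma$ and
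\[
\nu=\sum_{j=1}^N\delta_{\theta_j}-\frac\varsigma2(\delta_0+\delta_\pi)-M\frac{\mathrm{d}\theta}{2\pi},\qquad S(h)=\int_\TT h\dd\nu .
\]
The measure $\nu$ has total mass zero. Let
\[
L(u)=\Re\big(2w\log(1-e^{iu})\big),\qquad L_x=L(\cdot-x),\qquad F(x)=e^{S(L_x)}.
\]
The ratio $f_N/F$ is deterministic and depends on the group only through $\varsigma$. Hence $\mu_{N,w}$ has density $F/\E F$. The Gaussian counterpart of $S$ is $\tilde S(h)=2\Re\sum_{k\ge1}\sqrt k\,\cN_k\hat h(k)$. With $\check h(\theta)=h(-\theta)$, its covariance is
\[
\langle h_1,h_2\rangle=[h_1,h_2]+\varsigma^2[h_1,\check h_2],\qquad [h_1,h_2]=\sum_{k\in\mathbb{Z}}|k|\,\hat h_1(k)\hat h_2(-k).
\]

We use the scales
\[
T=\log M,\qquad \ell=e^{T^{1/4}},\qquad m=\lfloor M/\ell^2\rfloor,\qquad \Delta=e^{T^{3/10}}/M,
\]
and the set $I=\{x:|\sin x|\ge1/T\}$. Throughout, $N$ is large and $C$ is a constant that depends only on $w$ and may change from line to line. We abbreviate $T^C\ell^{-2}$ by $\eps$, so that $\eps\le1/\ell$. Let $\cH$ be the set of smooth $h:\TT\to\mathbb{R}$ with
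\[
\|h^{(j)}\|_{L^1}\le T^2m^{j-1},\qquad 1\le j\le4.
\]
For $r\in\{1,2\}$, we call $(x_1,\dots,x_r)$ \emph{separated} if its points lie in one half circle, at distance at least $\Delta$ from each other and from $0$ and $\pi$. Finally, let $\vartheta(x)=-\varsigma^2\Re(w^2\log(1-e^{-2ix}))$. Let $\kappa=\kappa(w)$ be the mean of $f_M(x)$ over $U(M)$, which by \cite{KS} is
\begin{equation}\label{eq:kappa}
\kappa(w)=\prod_{j=1}^M\frac{\Gamma(j)\Gamma(j+2\alpha)}{\Gamma(j+w)\Gamma(j+\bar w)}\asymp M^{|w|^2}.
\end{equation}

The first ingredient is a Fisher-Hartwig formula with a mesoscopic potential. For fixed points and a fixed analytic potential its leading term is due to Deift, Its and Krasovsky \cite{DIK}. Uniform versions with a fixed potential are in \cite{FK}.

\begin{proposition}\label{prop:FH}
Uniformly in $h\in\cH$ and separated $(x_1,\dots,x_r)$,
\begin{align*}
\log\E\Big(e^{S(h)}\prod_{a=1}^rF(x_a)\Big)={}&r\log\kappa+\sum_a\vartheta(x_a)+\sum_{a<a'}\cC(x_a,x_{a'})\\
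&+\sum_a\langle h,L_{x_a}\rangle+\tfrac12\langle h,h\rangle+\cO(1/\ell).
\end{align*}
\end{proposition}

Let $h_x(\theta)=-2\sum_{k\le m}k^{-1}\Re(we^{ik(\theta-x)})$ be the truncated Fourier series of $L_x$. Its derivative is a combination of a Dirichlet kernel and its conjugate, so Bernstein's inequality gives $\|h_x^{(j)}\|_{L^1}=\cO(Tm^{j-1})$. Thus bounded linear combinations of one or two of the $h_x$ lie in $\cH$. Moreover $\tilde S(h_x)=X_m(x)$ and $\langle h_x,h_y\rangle=\langle h_x,L_y\rangle=\cC_m(x,y)$. We define
\[
Y(x)=S(h_x),\qquad W(x)=\frac{F(x)}{\kappa e^{\vartheta(x)}}\,e^{-Y(x)+\cC_m(x)/2}.
\]
By Proposition \ref{prop:FH}, the density of $\mu_{N,w}$ on $I$ is $(1+\cO(1/\ell))e^{Y-\cC_m/2}W$. The second and main ingredient replaces $Y$ by a Gaussian field while keeping the weight $W$.

\begin{proposition}\label{prop:replace}
Let $X_m$ be independent of $U$. Let $g\ge0$ be smooth and supported in $I$, with $|g|+|g'|\le T^2$. Then
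\[
\E\exp\Big(-\int g\,e^{Y-\cC_m/2}\,W\dd x\Big)=\E\exp\Big(-\int g\,\cE_m\,W\dd x\Big)+\cO(1/\ell).
\]
\end{proposition}

The third ingredient concerns only the Gaussian field. Put $\lambda=1$ if $|w|<1$ and $\lambda=\sqrt T$ otherwise. Put $\mu_w=0$ if $|w|>1$, and let $B=Me^{-T^{1/3}}$.

\begin{proposition}\label{prop:gauss}
The measure $\mu_w$ is almost surely finite. As $N\to\infty$, in probability,
\[
\text{(a)}\quad\lambda\,\cE_m(x)\dd x\to\mu_w\ \text{ weakly on }\TT,\qquad\qquad
\text{(b)}\quad\lambda\int_\TT\cE_m1_{\{\cE_m>B\}}\dd x\to0 .
\]
\end{proposition}

By (b), the Gaussian mass is spread over so many intervals of length $\Delta$ that the independent weight $W$ averages to $1$. This gives Theorem \ref{thm:main}, and no barrier estimate is ever needed for the random matrix.

Several of the tools are borrowed. The change of variables behind the loop equation goes back to Johansson \cite{Joh}; see \cite{Lam} for mesoscopic scales and \cite{LLW} for its combination with Stein's method. In Proposition \ref{prop:FH} we split each singularity into a local part, handled by determinantal decoupling, and a smooth part, handled by the loop equation. This is the surgery of Bourgade and Falconet \cite{BF}. The interpolation in Proposition \ref{prop:replace} is modelled on Kahane's \cite{Kah}, which Junnila and Saksman \cite{JS} used at criticality. Discarding points that are too thick is an idea from \cite{Ber}, and a cutoff like $B$ also appears in \cite{CFG}.

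Section \ref{sec:prelim} contains the estimates on the eigenangles. Sections \ref{sec:FH}, \ref{sec:replace} and \ref{sec:gauss} prove the three propositions, and Section \ref{sec:proof} proves the theorem.

\section{Rigidity and a Change of Variables}\label{sec:prelim}

Let $\omega=\nu+M\,\mathrm{d}\theta/2\pi$. For $U(N)$ put $n=N$ and $c_0=0$; the eigenangles have density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^2$. In the other cases, relabel so that $\theta_1,\dots,\theta_n$ are the eigenangles in $(0,\pi)$. Then
\[
\omega=\sum_{j\le n}(\delta_{\theta_j}+\delta_{-\theta_j})+c_0\delta_0+c_\pi\delta_\pi
\]
with deterministic $c_0,c_\pi\in\{\pm\frac12\}$. By Weyl's formula the density is proportional to
\begin{equation}\label{eq:Weyl}
\prod_{j<k}(\cos\theta_j-\cos\theta_k)^2\prod_j\sin^{2c_0+1}(\theta_j/2)\cos^{2c_\pi+1}(\theta_j/2).
\end{equation}
In all cases $\theta_1,\dots,\theta_n$ form a determinantal process with projection kernel
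\[
K(x,y)=K_M(x-y)-2c_0K_M(x+y),\qquad K_M(u)=\frac{\sin(Mu/2)}{2\pi\sin(u/2)};
\]
see \cite[Chapter 3]{Mec}. The reflection $\theta\mapsto-\theta$ preserves the law of $\nu$ and exchanges $w$ with $\bar w$. In Lemma \ref{lem:tilt} and in Section \ref{sec:FH} we may therefore take separated points to lie in $(0,\pi)$.

\subsection{Rigidity}

Let $R=1+\sup|\nu(\mathcal{J})|$, where the supremum is over all arcs $\mathcal{J}$. Since $\nu(\TT)=0$,
\begin{equation}\label{eq:BV}
|S(h)|\le R\cdot(\text{total variation of }h).
\end{equation}

\begin{lemma}\label{lem:R}
For all $s\ge0$ we have $\E e^{sR}\le e^{C(1+s^2)T}$. In particular $\E R^2\le CT^2$.
\end{lemma}

\begin{proof}
We use Verblunsky coefficients, as in \cite{Kil}. Let $n'=(1+\varsigma^2)n$, and let $z_1,\dots,z_{n'}$ be the eigenvalues other than the fixed ones at $\pm1$. By Killip and Nenciu \cite{KN}, they are distributed as the zeros of $\Phi_{n'}$, where
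\[
\Phi_0=1,\qquad\Phi_{k+1}=z\Phi_k-\bar\gamma_k\Phi_k^*,\qquad\Phi_k^*(z)=z^k\overline{\Phi_k(1/\bar z)}.
\]
The coefficients $\gamma_k$ are independent and $|\gamma_{n'-1}|=1$. Write $j=n'-k$ and let $j\ge2$. For $U(N)$, $\gamma_k$ has density proportional to $(1-|z|^2)^{j-2}$ on the unit disc. Otherwise it has density proportional to $(1-x)^{s_k-1}(1+x)^{t_k-1}$ on $(-1,1)$, where $s_k,t_k\ge1/2$ are both $j/2+\cO(1)$. In either case $|\E\gamma_k|\le C/j$ and $\E e^{j|\gamma_k|^2/C}\le2$.

The Blaschke product $Q_k=z\Phi_k/\Phi_k^*$ depends only on $\gamma_0,\dots,\gamma_{k-1}$, and $\Phi^*_{k+1}=\Phi_k^*(1-\gamma_kQ_k)$. Taking logarithms in the disc and letting $z\to e^{ix}$ gives, almost surely,
\[
A(x):=\sum_{l\le n'}\Im\log(1-e^{ix}\bar z_l)=\sum_{k<n'}\xi_k,\qquad \xi_k=\Im\log\big(1-\gamma_kQ_k(e^{ix})\big).
\]
We have $|\xi_k|\le\frac\pi2|\gamma_k|$ and $\xi_k=-\Im(\gamma_kQ_k(e^{ix}))+\cO(|\gamma_k|^2)$. So, given $\gamma_0,\dots,\gamma_{k-1}$, the variable $\xi_k$ has mean $\cO(1/j)$ and is sub-Gaussian with variance parameter $\cO(1/j)$. Hence $\E e^{\pm sA(x)}\le e^{C(1+s^2)T}$.

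Now $A(y)-A(x)=-\pi\nu((x,y))+\cO(1)$, and $\omega$ is a positive measure apart from at most two atoms of size $1/2$. Therefore $R\le C+C\max|A(x)|$, with the maximum over $M$ equally spaced points. Bounding the exponential of the maximum by a sum proves the lemma.
\end{proof}

Rigidity survives the changes of measure that we need.

\begin{lemma}\label{lem:tilt}
Let $\Xi=e^{S(h)}\prod_aF(x_a)$ with $h\in\cH$ and $(x_a)$ separated. Then
\[
\E\big(\Xi\,e^R1_{\{R>T^6\}}\big)\le M^{-1}\E\,\Xi .
\]
\end{lemma}

\begin{proof}
The function $L(u)-2\alpha\log\min(1,M|u|)$ on $[-\pi,\pi]$ has total variation $\cO(T)$ on $\TT$. So by \eqref{eq:BV},
\[
\Xi=\Pi\,e^{\cO(RT^2)},\qquad\Pi=\prod_a\prod_{j\le n}\min(1,M|\theta_j-x_a|)^{2\alpha}.
\]
For $\phi\ge0$ we have $\E\prod_j\phi(\theta_j)=\det(1+(\phi-1)K)\le\exp\int(\phi-1)K(x,x)\dd x$, and $K(x,x)\le M$. Hence $\E\Pi^{q}\le C$ for a fixed $q>1$ with $2\alpha q>-1$. Also $\E|\log\Pi|\le C$.

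Fix $q'\in(1,q)$. Lemma \ref{lem:R} and H\"older's inequality give $\E\,\Xi^{q'}\le e^{CT^5}$, and Jensen's inequality gives $\E\,\Xi\ge e^{-CT^3}$. Since $e^R1_{\{R>T^6\}}\le e^{2R-T^6}$, a second use of H\"older's inequality bounds the left-hand side by $e^{CT^5-T^6}$.
\end{proof}

\subsection{The Change of Variables}

For smooth $h$ let $h^\sharp=h+\varsigma^2\check h-(1+\varsigma^2)\hat h(0)$. Let $\psi$ be the conjugate function of $h^\sharp$, so that $\hat\psi(k)=-i\,\mathrm{sgn}(k)\widehat{h^\sharp}(k)$. Let $\varphi_s$ be the flow on $\TT$ of the vector field $v=\psi/M$. If $\varsigma\neq0$ then $v$ is odd, so the flow preserves $(0,\pi)$ and commutes with the reflection. Applying it to all eigenangles gives
\begin{equation}\label{eq:cov}
\E\,\Xi(\theta)=\E\big(J_s(\theta)\,\Xi(\varphi_s\theta)\big)
\end{equation}
for integrable $\Xi$, where $J_s$ is the Jacobian times the ratio of the densities.

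We write $\cD_h$ for the derivative at $s=0$. In $\cD_h\log F(x)$ the point $x$ is moved by the flow together with the eigenangles. The function $\sin\frac{\varphi_su-\varphi_su'}2/\sin\frac{u-u'}2$ is smooth and positive, and the flow preserves the cyclic order. So for fixed $N$, both $\log J_s$ and the change in $\log F(x)$ are smooth in $s$, with derivatives bounded uniformly in the eigenangles. Note also that $\cD_h$ is linear in $h$.

\begin{lemma}\label{lem:flow}
For $h,h_1\in\cH$ and $x\notin\{0,\pi\}$ we have $\|v\|_\infty\le T^C/M$, $|\partial_x\langle h,L_x\rangle|\le T^Cm$, and
\begin{align*}
\cD_hJ&=S(h)+\cO(\eps R^2),\\
\cD_hS(h_1)&=-\langle h,h_1\rangle+\cO(\eps R^2),\\
\cD_h\log F(x)&=-\langle h,L_x\rangle+\cO(\eps R^2).
\end{align*}
\end{lemma}

\begin{proof}
Splitting the kernel $\cot(u/2)$ of the conjugation at $|u|=1/m$ gives
\[
\|\psi^{(j)}\|_{L^1}\le CT\|h^{(j)}\|_{L^1}+Cm^{-1}\|h^{(j+1)}\|_{L^1}\le T^Cm^{j-1},\qquad 1\le j\le3.
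\]
Hence $\|\psi\|_\infty\le T^C$ and $\|\psi'\|_\infty\le T^Cm$. Let $b=\Im w$. Since $\hat L(k)=-w/k$ for $k\geq1$,
\begin{equation}\label{eq:shift}
\langle h,L_x\rangle=-\alpha h^\sharp(x)-b\psi(x).
\end{equation}
This proves the first two bounds.

Let $\Psi(u,u')=(\psi(u)-\psi(u'))\cot\frac{u-u'}2$. It is smooth and symmetric, equals $2\psi'(u)$ on the diagonal, and has mean $h^\sharp(u)$ in $u'$. We claim that
\begin{equation}\label{eq:Psi}
\|\partial_u\partial_{u'}\Psi\|_{L^1(\TT^2)}\le T^Cm .
\end{equation}
Write $t=u-u'\in[-\pi,\pi]$. For $|t|\ge1/m$ the mixed derivative is at most
\[
C\,\frac{|\psi'(u)|+|\psi'(u')|}{t^2}+C\,\frac{|\psi(u)-\psi(u')|}{|t|^3},
\]
which integrates to at most $Cm\|\psi'\|_{L^1}$. For $|t|<1/m$ use $\Psi=t\cot(t/2)\int_0^1\psi'(u'+st)\dd s$. This region contributes at most $Cm^{-1}\sum_{j\le3}\|\psi^{(j)}\|_{L^1}$, and \eqref{eq:Psi} follows.

By \eqref{eq:BV} and \eqref{eq:Psi}, the function $x\mapsto\int\Psi(u,x)\,\nu(\mathrm{d}u)$ has total variation at most $T^CmR$. Its mean is $S(h^\sharp)=\cO(T^2R)$. Thus
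\begin{equation}\label{eq:Psi2}
\sup_x\Big|\int\Psi(u,x)\,\nu(\mathrm{d}u)\Big|\le T^CmR,\qquad\Big|\iint\Psi\dd\nu\dd\nu\Big|\le T^CmR^2 .
\end{equation}

For $U(N)$,
\[
M\cD_hJ=\sum_j\psi'(\theta_j)+\sum_{j\ne k}\psi(\theta_j)\cot\frac{\theta_j-\theta_k}2=\frac12\iint\Psi\dd\omega\dd\omega .
\]
In the other cases, \eqref{eq:Weyl} and the identity $2\cot\theta=\cot\frac\theta2-\tan\frac\theta2$ give
\begin{align*}
M\cD_hJ={}&\sum_j\psi'(\theta_j)+\sum_{j\ne k}\psi(\theta_j)\Big(\cot\frac{\theta_j-\theta_k}2+\cot\frac{\theta_j+\theta_k}2\Big)\\
&+\sum_j\psi(\theta_j)\Big((c_0+\tfrac12)\cot\frac{\theta_j}2-(c_\pi+\tfrac12)\tan\frac{\theta_j}2\Big)\\
={}&\frac14\iint\Psi\dd\omega\dd\omega-\frac{\psi'(0)+\psi'(\pi)}8 .
\end{align*}
In all cases $\iint\Psi\dd\omega\dd\omega=2M(1+\varsigma^2)S(h)+\iint\Psi\dd\nu\dd\nu$. With \eqref{eq:Psi2} and $m/M\le\ell^{-2}$ this proves the formula for $\cD_hJ$.

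Next, $\cD_hS(h_1)=\int vh_1'\dd\omega=-\langle h,h_1\rangle+S(\psi h_1')/M$, and $\psi h_1'$ has total variation at most $T^Cm$. Finally, $L'(u)=\alpha\cot(u/2)-b$ for $u\ne0$, so
\begin{align*}
\cD_h\log F(x)&=\frac1M\int\big(\alpha\Psi(u,x)-b\psi(u)+b\psi(x)\big)\,\omega(\mathrm{d}u)\\
&=\alpha h^\sharp(x)+b\psi(x)+\frac1M\int\big(\alpha\Psi(u,x)-b\psi(u)\big)\,\nu(\mathrm{d}u).
\end{align*}
Now apply \eqref{eq:BV}, \eqref{eq:shift} and \eqref{eq:Psi2}.
\end{proof}

\section{Proof of Proposition \ref{prop:FH}}\label{sec:FH}

The flows below move points by at most $T^C/M=o(\Delta)$. We use without comment that Lemmas \ref{lem:tilt} and \ref{lem:local} remain true with $\Delta/4$ in place of $\Delta$.

\subsection{The Local Part}

Fix a smooth $\chi:\mathbb{R}\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ near $0$. For $|u|\le\pi$ put
\[
\Lambda(u)=\chi(mu)\big(L(u)+2\alpha\log m\big),\qquad V=L-\Lambda ,
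\]
and denote translates by $\Lambda_x$ and $V_x$. We have $L(u)+2\alpha\log m=2\alpha\log|mu|+\cO(1)$ and $2\alpha>-1$. Therefore
\begin{equation}\label{eq:Lambda}
\|\Lambda\|_{L^1}+\|e^\Lambda-1\|_{L^1}\le C/m,\qquad e^{\Lambda(u)}\ge\ell^{-C}\quad\text{for }|u|\ge1/M .
\end{equation}
The function $V$ is smooth, with $\|V^{(j)}\|_{L^1}=\cO(Tm^{j-1})$.

\begin{lemma}\label{lem:local}
There is $D>0$, depending only on $M$ and $w$, such that uniformly in separated $(x_a)$,
\[
\E\prod_ae^{S(\Lambda_{x_a})}=(1+\cO(1/\ell))D^r .
\]
\end{lemma}

\begin{proof}
We have $S(\Lambda_{x_a})=\sum_{j\le n}\Lambda(\theta_j-x_a)-M\hat\Lambda(0)$. Let $\mathcal{J}_a$ be the interval of radius $1/m$ around $x_a$. On $\mathcal{J}_a$ write $e^{\Lambda_{x_a}}-1=\tau\phi^2$ with $\phi\ge0$ and $\tau=\pm1$. The expectation is $e^{-rM\hat\Lambda(0)}\det(1+\tau\phi K\phi)$, with the determinant taken on $\bigoplus_aL^2(\mathcal{J}_a)$.

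Write $\tau\phi K\phi=A+A'$, where $A$ is block diagonal with blocks $\tau\phi P\phi$, and $P$ has kernel $K_M(x-y)$. On an interval of length $2\pi$ centred at $x_a$, the operator $P$ is an orthogonal projection of rank $M$. A unit vector in its range has squared modulus at most $M/2\pi$. So at most $1/\pi$ of its squared norm lies within $1/M$ of $x_a$. By \eqref{eq:Lambda}, the operator $H=Pe^{\Lambda_{x_a}}P$ on the range of $P$ therefore satisfies $H\ge\ell^{-C}$. Now
\[
\det(1+\tau\phi P\phi)=\det H,\qquad(1+\tau\phi P\phi)^{-1}=1-\tau\phi PH^{-1}P\phi,\qquad\|\phi P\|^2\le CM/m .
\]
Thus $\|(1+A)^{-1}\|\le\ell^C$. Also $\det H$ is positive and does not depend on $x_a$.

On $\mathcal{J}_a\times\mathcal{J}_{a'}$, the kernel of $A'$ is a bounded combination of at most four terms of the form
\[
\tau(x)\phi(x)\phi(y)\,\frac{e^{\pm iM(x\pm y)/2}}{\sin((x\pm y)/2)},
\]
in which $x\pm y$ stays at distance at least $\Delta/2$ from $2\pi\mathbb{Z}$. Expand the reciprocal of the sine in powers of $x-x_a$ and $y-x_{a'}$. The term of order $(j,k)$ is a rank one operator of norm at most $(C/m\Delta)^{j+k+1}$. Hence $A'$ has trace norm at most $C/(m\Delta)$, and
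\[
\frac{\det(1+A+A')}{\det(1+A)}=1+\cO\Big(\frac{\ell^C}{m\Delta}\Big)=1+\cO(1/\ell).
\]
Take $D=e^{-M\hat\Lambda(0)}\det H$.
\end{proof}

\subsection{The Smooth Part}

For $h\in\cH$ and $x=(x_1,\dots,x_r)$, let $\Xi_t=e^{tS(h)}\prod_aF(x_a)$ and $z_h(t,x)=\E\,\Xi_t$, where $0\le t\le1$. By \eqref{eq:cov} and Lemma \ref{lem:flow},
\[
\partial_s\big|_{s=0}\,z_h(t,\varphi_sx)=\E\Big(\Xi_t\Big(S(h)-t\langle h,h\rangle-\sum_a\langle h,L_{x_a}\rangle+\cO(\eps R^2)\Big)\Big),
\]
while $\partial_tz_h(t,x)=\E(\Xi_tS(h))$. The terms with $S(h)$ cancel along $t\mapsto(t,\varphi_{-t}x)$. Using Lemma \ref{lem:tilt} for the error and the first two bounds of Lemma \ref{lem:flow}, we get
\[
\frac{\mathrm{d}}{\mathrm{d}t}\log z_h(t,\varphi_{-t}x)=t\langle h,h\rangle+\sum_a\langle h,L_{x_a}\rangle+\cO(\eps).
\]
With $z(x)=\E\prod_aF(x_a)$, integration gives
\begin{equation}\label{eq:transport}
\log z_h(1,\varphi_{-1}x)=\log z(x)+\sum_a\langle h,L_{x_a}\rangle+\tfrac12\langle h,h\rangle+\cO(\eps).
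\end{equation}

First take $h=-\sum_aV_{x_a}$, and put $y=\varphi_{-1}x$. Then
\[
e^{S(h)}\prod_aF(y_a)=\prod_ae^{S(\Lambda_{y_a})}e^{S(V_{y_a}-V_{x_a})},\qquad|S(V_{y_a}-V_{x_a})|\le R|x_a-y_a|\,\|V''\|_{L^1}\le\eps R .
\]
By Lemmas \ref{lem:tilt} and \ref{lem:local}, $z_h(1,y)=(1+\cO(1/\ell))D^r$. Inserting this in \eqref{eq:transport} and using $V=L-\Lambda$ gives
\[
\log z(x)=r\log D+\frac12\sum_{a,a'}\Big(\langle L_{x_a},L_{x_{a'}}\rangle-\langle\Lambda_{x_a},\Lambda_{x_{a'}}\rangle\Big)+\cO(1/\ell).
\]
Here the Fourier series are Abel summed; the combined series converges absolutely.

Expand each $\langle\cdot,\cdot\rangle$ in terms of $[\cdot,\cdot]$. The difference $[L_{x_a},L_{x_a}]-[\Lambda_{x_a},\Lambda_{x_a}]$ is a number that depends only on $M$ and $w$. The remaining terms in $L$ are $\varsigma^2[L_{x_a},\check L_{x_a}]=2\vartheta(x_a)$ and, for $a\ne a'$, $\langle L_{x_a},L_{x_{a'}}\rangle=\cC(x_a,x_{a'})$. Each remaining term in $\Lambda$ pairs two functions whose supports are at distance of order $\Delta$ or more. The Abel sums of $\sum_k|k|e^{iku}$ are uniformly $\cO(u^{-2})$ on $[-\pi,\pi]$, so these terms are $\cO((m\Delta)^{-2})$ by \eqref{eq:Lambda}.

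This proves the proposition for $h=0$, with some number $\kappa'$ in place of $\kappa$ that depends only on $M$ and $w$. The case $r=1$ for the group $U(M)$ shows that $\log\kappa'=\log\kappa+\cO(1/\ell)$.

For general $h$, apply \eqref{eq:transport} at $\varphi_1x$. The functions $\vartheta$ and $\cC$ have derivatives $\cO(1/\Delta)$ near separated points. So replacing $\varphi_1x$ by $x$ on the right-hand side costs $\cO(T^C/(M\Delta)+\eps)=\cO(1/\ell)$. \qed

\section{Proof of Proposition \ref{prop:replace}}\label{sec:replace}

For $t\in[0,1]$ put
\[
\rho_t=e^{\sqrt t\,Y+\sqrt{1-t}\,X_m-\cC_m/2}\,W=\kappa^{-1}e^{-\vartheta}\,F\,e^{(\sqrt t-1)Y+\sqrt{1-t}\,X_m}.
\]
Let $\Gamma(\mathrm{d}x)=g(x)\rho_t(x)\dd x$ and $Z=\Gamma(\TT)$. Proposition \ref{prop:FH} with $h=(\sqrt t-1)h_x$ gives
\begin{equation}\label{eq:rho}
\E\rho_t(x)=1+\cO(1/\ell),\qquad x\in I.
\end{equation}
We must compare $\E e^{-Z}$ at $t=1$ and at $t=0$. For $0<t<1$,
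\begin{equation}\label{eq:ddt}
\frac{\mathrm{d}}{\mathrm{d}t}\E e^{-Z}=-\frac1{2\sqrt t}\,\E\Big(e^{-Z}\!\int Y\dd\Gamma\Big)+\frac1{2\sqrt{1-t}}\,\E\Big(e^{-Z}\!\int X_m\dd\Gamma\Big).
\end{equation}
By Gaussian integration by parts, the last expectation equals $\sqrt{1-t}\,\mathcal{Q}$, where
\[
\mathcal{Q}=\E\Big(e^{-Z}\int\Big(\cC_m(y,y)-\int\cC_m(y,x)\,\Gamma(\mathrm{d}x)\Big)\Gamma(\mathrm{d}y)\Big).
\]
We show that the matrix obeys almost the same rule:
\begin{equation}\label{eq:IBP}
\E\Big(e^{-Z}\!\int Y\dd\Gamma\Big)=\sqrt t\,\mathcal{Q}+\cO(\eps).
\end{equation}
Then \eqref{eq:ddt} is $\cO(\eps/\sqrt t)$, and the proposition follows by integration.

Condition on $X_m$. Let $u$ be a smooth deterministic function, and move the eigenangles by the flow of some $h$. Substituting $x\mapsto\varphi_sx$ in the integral over $x$ gives
\begin{equation}\label{eq:Dint}
\cD_h\int u\dd\Gamma=\int u\,(\cD_h\log\rho_t)\dd\Gamma+\int(vug)'\rho_t\dd x .
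\end{equation}
In $\cD_h\log\rho_t(x)$ the point $x$ moves with the flow, so
\[
\cD_h\log\rho_t(x)=\cD_h\log F(x)+(\sqrt t-1)\cD_hS(h_x)+v(x)\big(-\vartheta'+(\sqrt t-1)Y'+\sqrt{1-t}\,X_m'\big)(x).
\]
Let $\tilde R=\sup|X_m|$. Both $Y$ and $X_m$ are trigonometric polynomials of degree $m$, so Bernstein's inequality gives $|Y'|\le CmTR$ and $|X_m'|\le m\tilde R$. It also shows that $\tilde R$ is at most twice the maximum of $|X_m|$ over $\cO(m)$ points, whence $\E\tilde R\le CT$. Since $|\vartheta'|\le CT$ on $I$, Lemma \ref{lem:flow} yields, for $x,y\in I$,
\begin{equation}\label{eq:Drho}
\cD_{h_y}J=Y(y)+\cO(\eps R^2),\qquad\cD_{h_y}\log\rho_t(x)=-\sqrt t\,\cC_m(y,x)+\cO\big(\eps(R^2+\tilde R)\big).
\end{equation}

Differentiating \eqref{eq:cov} for $\Xi=e^{-Z}\int u\dd\Gamma$ gives $\E(\Xi\,\cD_hJ+\cD_h\Xi)=0$. This is legitimate because, for fixed $N$ and $X_m$, the difference quotients are dominated by a constant times $1+\int F$, with the integral over a small neighbourhood of $I$.

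Now write $h_y=\sum_ju_j(y)b_j$, where $b_j$ runs through the functions $\cos k\theta$ and $\sin k\theta$ with $1\le k\le m$. Apply the last identity with $h=b_j$ and $u=u_j$, and sum over $j$. Let $v_y$ be the vector field of $h_y$. By \eqref{eq:Dint} and linearity in $h$,
\begin{align*}
0={}&\E\Big(e^{-Z}\int\Big(\cD_{h_y}J+\cD_{h_y}\log\rho_t(y)-\int\cD_{h_y}\log\rho_t(x)\,\Gamma(\mathrm{d}x)\Big)\Gamma(\mathrm{d}y)\Big)\\
&+\E\Big(e^{-Z}\int\frac{\mathrm{d}}{\mathrm{d}y}\big(v_y(y)g(y)\big)\rho_t(y)\dd y\Big)-\E\Big(e^{-Z}\iint(v_yg)'(x)\rho_t(x)\dd x\,\Gamma(\mathrm{d}y)\Big).
\end{align*}

The function $v_y(x)$ is bounded by $T^C/M$, and it is a trigonometric polynomial of degree $m$ in each variable. So both derivatives in the second line are $\cO(\eps)$. Since $(1+Z)e^{-Z}\le1$, that line is $\cO(\eps)$ by \eqref{eq:rho}. In the first line we insert \eqref{eq:Drho}. The error terms contribute $\cO(\eps)$, because $(Z+Z^2)e^{-Z}$ is bounded and $\E(R^2+\tilde R)\le CT^2$. What remains is \eqref{eq:IBP}. \qed

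\section{Proof of Proposition \ref{prop:gauss}}\label{sec:gauss}

The complement of $I$ has length $\cO(1/T)$. It therefore contributes $\cO(T^{-1/2})$ to the expected mass of $\lambda\cE_m\dd x$, and may be ignored. Put $\sigma(x)=1-\log|\sin x|$, which is $\cO(\log T)$ on $I$. By \eqref{eq:Ck} and summation by parts, uniformly in $k$,
\begin{equation}\label{eq:var}
\tfrac12\cC_k(x)=|w|^2\log k+\cO(\sigma(x)).
\end{equation}
By the Cameron-Martin formula, under the probability measure $\cE_m(x)\,\mathbb{P}$,
\begin{equation}\label{eq:CM}
\big(\log\cE_k(x)\big)_{k\le m}\ \text{ has the law that }\ \big(X_k(x)+\tfrac12\cC_k(x)\big)_{k\le m}\ \text{ has under }\mathbb{P}.
\end{equation}
The same formula gives $\E|\cE_k'(x)|=\E|X_k'(x)|\le Ck$. Since $\sup\cE_k\le\int(\cE_k+|\cE_k'|)\dd x$, we get $\E\sup\cE_k\le Ck$. So for $A\ge3$ the event
\[
\Omega_A=\big\{\sup\cE_m\le Am\big\}\cap\big\{\sup\cE_{2^j}\le Aj^22^j\ \text{ whenever }2\le2^j\le m\big\}
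\]
has probability at least $1-C/A$. Below, $A$ is fixed as $N\to\infty$ and is then sent to infinity.

\subsection{The Non-Critical Cases}

Let $|w|<1$. Then (a) is the definition of $\mu_w$. By \eqref{eq:var}, \eqref{eq:CM} and Chebyshev's inequality, for $x\in I$,
\[
\E\big(\cE_m(x)1_{\{\cE_m(x)>B\}}\big)=\mathbb{P}\big(X_m(x)>(1-|w|^2+o(1))T\big)=\cO(1/T).
\]
This gives (b).

Let $|w|>1$. In the same way,
\[
\E\big(\cE_m(x)1_{\Omega_A}\big)\le\mathbb{P}\big(X_m(x)\le(1-|w|^2+o(1))T\big)=\cO(1/T).
\]
So $\sqrt T\int\cE_m\dd x\to0$ in probability, which gives both (a) and (b).

\subsection{The Critical Case}

Let $|w|=1$. We use the following ballot estimate \cite[Probability Result 1]{Har}. If $G_1,\dots,G_k$ are independent centred Gaussians with variances in $[1/20,20]$, and $y\ge1$, then
\begin{equation}\label{eq:ballot}
\mathbb{P}\big(G_1+\dots+G_l\le y+10\log l\ \text{ for all }l\le k\big)\le Cy/\sqrt k .
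\end{equation}

Fix $x\in I$. The increment $X_{2^{j+1}}(x)-X_{2^j}(x)$ has variance $2\log2+\cO(2^{-j}/|\sin x|)$. This lies in $[1,2]$ for all $j\ge j_0$, for some $1\le j_0\le C\sigma(x)$. Let $j_1=\lfloor\frac12\log_2m\rfloor$. Under \eqref{eq:CM}, the conditions of $\Omega_A$ at the point $x$ imply, by \eqref{eq:var},
\[
X_{2^{j_0+l}}(x)-X_{2^{j_0}}(x)\le|X_{2^{j_0}}(x)|+\log A+C\sigma(x)+2\log l,\qquad1\le l\le j_1-j_0 .
\]
Condition on $X_{2^{j_0}}(x)$, which has variance $\cO(\sigma(x))$, and apply \eqref{eq:ballot}. We obtain
\begin{equation}\label{eq:edge}
\sqrt T\,\E\big(\cE_m(x)1_{\Omega_A}\big)\le C\big(\log A+\sigma(x)\big).
\end{equation}

The further condition $B<\cE_m(x)\le Am$ confines $X_m(x)$ to an interval of length at most $T^{1/3}+\log A$. The increment $X_m(x)-X_{2^{j_1}}(x)$ is independent of the variables used so far, and has variance at least $T/2$. So inserting $1_{\{\cE_m(x)>B\}}$ improves \eqref{eq:edge} by a factor $C(T^{1/3}+\log A)/\sqrt T$. Since $\sigma$ is integrable, this proves (b).

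For (a) we use \cite[Theorem 1.1]{JS}, which in our setting reads as follows. Take two sequences of smooth centred Gaussian fields on a compact interval. Suppose that the difference of their covariances is uniformly bounded, and tends to zero uniformly outside each neighbourhood of the diagonal. Suppose also that the normalized exponentials of the first sequence, multiplied by given constants, converge in distribution to a measure without atoms. Then those of the second, multiplied by the same constants, converge in distribution to the same measure.

On a compact arc in a half circle, the covariances of $X_m$ and $X^{(m)}$ both equal $2\log\min(m,|x-y|^{-1})+\cO(1)$. Away from the diagonal both converge uniformly to $\cC$. Since $\log m\sim T$, it follows from \eqref{eq:critical} that $\sqrt T\int g\,\cE_m\dd x\to\mu_w(g)$ in distribution, for every continuous $g$ supported in such an arc.

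To obtain convergence in probability, let $h$ be a trigonometric polynomial. Put $\xi=e^{\tilde S(h)-\langle h,h\rangle/2}$ and $\eta(x)=\langle h,L_x\rangle$. For bounded continuous $\Phi$ and large $N$, the Cameron-Martin formula gives
\[
\E\Big(\xi\,\Phi\Big(\sqrt T\!\int g\,\cE_m\dd x\Big)\Big)=\E\,\Phi\Big(\sqrt T\!\int ge^\eta\,\cE_m\dd x\Big)\longrightarrow\E\,\Phi\big(\mu_w(ge^\eta)\big)=\E\big(\xi\,\Phi(\mu_w(g))\big).
\]
The last equality is the same formula applied to \eqref{eq:critical}. The variables $\xi$ span a dense subspace of $L^2(\mathbb{P})$. Taking $\Phi=\arctan$ and $\Phi=\arctan^2$ gives weak convergence in $L^2(\mathbb{P})$ together with convergence of norms, and hence convergence in probability.

Finally, by \eqref{eq:edge}, the mass that $\sqrt T\cE_m\dd x$ gives to $\{|\sin x|<\delta\}$ tends to zero in probability, as first $N\to\infty$ and then $\delta\to0$. Thus $\mu_w$ is finite and (a) holds on all of $\TT$. \qed

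\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first record the moments of $W$. Fix $q>1$ with $q\alpha>-1/2$. Uniformly for $x,y\in I$ that lie in one half circle and satisfy $|x-y|\ge\Delta$,
\begin{equation}\label{eq:W}
\E W(x)=1+o(1),\qquad\E\big(W(x)W(y)\big)=1+o(1),\qquad\E W(x)^q\le\ell^C .
\end{equation}
The first formula is Proposition \ref{prop:FH} with $h=-h_x$. With $h=-h_x-h_y$, the proposition gives
\[
\log\E\big(W(x)W(y)\big)=\cC(x,y)-\cC_m(x,y)+\cO(1/\ell),
\]
and $\cC(x,y)-\cC_m(x,y)=\cO(1/(m\Delta))$ by summation by parts. For the third formula, apply the proposition with $qw$ in place of $w$ and with $h=-qh_x$. This gives
\[
\E W(x)^q=(1+o(1))\,\kappa(qw)\,\kappa(w)^{-q}\,e^{(q^2-q)(\vartheta(x)-\cC_m(x)/2)} .
\]
On $I$ we have $\cC_m(x)/2=|w|^2\log m+\vartheta(x)+\cO(1)$. So by \eqref{eq:kappa} the right-hand side is $\cO((M/m)^{(q^2-q)|w|^2})$, as required.

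Fix a smooth $g_0\ge0$ on $\TT$. Choose a smooth $\zeta:\TT\to[0,1]$ that is supported in $I$, equals $1$ where $|\sin x|\ge2/T$, and satisfies $\zeta'=\cO(T)$. Put $g=\lambda\zeta g_0$. Both $\mu_{N,w}$ and $\cE_m\dd x$ have Lebesgue measure as their mean, so they give $\lambda(1-\zeta)g_0$ an expected integral $\cO(T^{-1/2})$. In particular, Proposition \ref{prop:gauss} shows that
\[
\tilde Z:=\int g\,\cE_m\dd x\longrightarrow\mu_w(g_0)\qquad\text{in probability.}
\]
We claim that, with $X$ independent of $U$,
\begin{equation}\label{eq:average}
\int g\,\cE_mW\dd x-\tilde Z\longrightarrow0\qquad\text{in probability.}
\end{equation}

Let $\cE^\flat=\cE_m1_{\{\cE_m\le B\}}$ and $W^\flat=\min(W,e^{T^{3/10}})$. By \eqref{eq:W},
\[
\E(W-W^\flat)\le\ell^Ce^{-(q-1)T^{3/10}}=o(1).
\]
Condition on $X$. The non-negative variable $\int g(\cE_mW-\cE^\flat W^\flat)\dd x$ has conditional mean at most $2\int g(\cE_m-\cE^\flat)\dd x+o(1)\tilde Z$. This tends to zero in probability by Proposition \ref{prop:gauss}(b). For the same reason, the conditional mean of $\int g\,\cE^\flat W^\flat\dd x$ differs from $\tilde Z$ by a quantity that tends to zero in probability.

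It remains to bound the conditional variance, which we do separately on each half circle. For $|x-y|\ge\Delta$, \eqref{eq:W} gives
\[
\mathrm{Cov}\big(W^\flat(x),W^\flat(y)\big)\le\E\big(W(x)W(y)\big)-\E W^\flat(x)\,\E W^\flat(y)=o(1).
\]
For $|x-y|<\Delta$ the covariance is at most $e^{2T^{3/10}}$. Hence the conditional variance is at most
\[
o(1)\tilde Z^2+2\|g\|_\infty\,\Delta B\,e^{2T^{3/10}}\tilde Z=o(1)\tilde Z^2+\cO\big(\sqrt T\,e^{3T^{3/10}-T^{1/3}}\big)\tilde Z .
\]
This tends to zero in probability, which proves \eqref{eq:average}.

By Proposition \ref{prop:FH}, the density of $\mu_{N,w}$ on $I$ is $(1+\cO(1/\ell))e^{Y-\cC_m/2}W$. Proposition \ref{prop:replace} and \eqref{eq:average} now give
\begin{equation}\label{eq:Laplace}
\lim_{N\to\infty}\E e^{-\lambda\mu_{N,w}(g_0)}=\lim_{N\to\infty}\E\exp\Big(-\int g\,\cE_mW\dd x\Big)=\E e^{-\mu_w(g_0)} .
\end{equation}

For $O(N)$, note that $M$, $\kappa$ and $\vartheta$ are the same for $SO(N)$ and $SO^-(N)$. So the mean of $F$ over $O(N)$ is also $(1+\cO(1/\ell))\kappa e^{\vartheta}$ on $I$. We discard $\lambda(1-\zeta)g_0$ as before and then condition on $\det U$. This gives \eqref{eq:Laplace} for $O(N)$ as well.

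Convergence of the Laplace functionals for all smooth $g_0\ge0$ implies convergence in distribution of the random measures on the compact space $\TT$. Since $T\sim\log N$, all three parts of Theorem \ref{thm:main} follow. \qed

\end{document}
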